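# The pointwise Talenti inequality for the Robin torsion function in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the symmetric decreasing rearrangement of the Robin torsion function of a bounded Lipschitz set in $\mathbb R^n$ lies below the Robin torsion function of the ball of the same volume. This holds for every $n\ge2$ and every positive Robin parameter. Equality at a single point forces the set to be a ball. The theorem extends to the $p$-Laplacian for all $1<p<\infty$ and to anisotropic operators. It settles both open problems of Alvino, Nitsch and Trombetti, a question of Bucur and Giacomini, and the three problems posed by Masiello and Paoli. We also prove quadratic stability for every Lebesgue norm of the torsion function, including its maximum. The proof uses a sup-convolution that turns the Robin solution into a Dirichlet subsolution on a set of no larger volume.

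## 1. Introduction

Throughout, $n\ge2$, $\beta>0$, and $\Omega\subset\mathbb R^n$ is a nonempty bounded open set with Lipschitz boundary, not necessarily connected. Its Robin torsion function solves
$$-\Delta u=1\ \text{ in }\Omega,\qquad \partial_\nu u+\beta u=0\ \text{ on }\partial\Omega .$$
On the ball $B_R$ with $|B_R|=|\Omega|$ the solution is
$$v(x)=\frac{R^2-|x|^2}{2n}+\frac{R}{n\beta}.$$
Let $u^\sharp$ be the symmetric decreasing rearrangement of $u$. For Dirichlet conditions, Talenti's theorem [18] gives $u^\sharp\le v$. We show that the same is true for Robin conditions.

### Previous results

Bucur and Giacomini [8] proved $\|u\|_1\le\|v\|_1$. They asked whether the ball also maximizes the other Lebesgue norms [9, Open Problem 1].

Alvino, Nitsch and Trombetti [3] proved $u^\sharp\le v$ for $n=2$. For $n\ge3$ they compared the Lorentz norms $L^{k,1}$ and $L^{2k,2}$ for $0<k\le n/(n-2)$, which include $L^1$ and $L^2$. For a general source $f\ge0$ they obtained the $L^1$ comparison when $n=2$. They posed two problems.

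* **Open Problem 1.** Does $u^\sharp\le v$ hold for $f\equiv1$ and $n\ge3$?
* **Open Problem 2.** Does the $L^1$ comparison hold for every $f\ge0$ when $n\ge3$?

Sannipoli [16] showed that the ball is a critical shape for every Lebesgue norm of $u$. The pointwise inequality was extended to the $p$-Laplacian for $p\le n/(n-1)$ by Amato, Gentile and Masiello [5], and to the planar anisotropic Laplacian in [17].

Masiello and Paoli [13] studied equality for $n=2$. They proved that $\Omega$ is a disk if $\min u=\min v$ and, in addition, $u^\sharp=v$ at one interior radius. They asked for such a theorem in higher dimensions, under weaker hypotheses, and for the $p$-torsion and anisotropic torsion problems.

Quadratic stability is known for $\|u\|_1$, by Bucur, Giacomini and Nahon [10]. Amato, Barbato, Cito, Masiello and Paoli [4] proved it for a range of Lorentz norms. For $n=2$ they also bounded $\|v-u^\sharp\|_\infty$ below by the cube of the Fraenkel asymmetry, with a constant independent of $\beta$.

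### New results

Fix $1<p<\infty$ and put $q=p/(p-1)$. Let $H$ be a norm on $\mathbb R^n$ which is smooth away from $0$, with $D^2(H^2)$ positive definite there. Let $H^\circ$ be the dual norm, and set
$$B_r=\{H^\circ<r\},\qquad \omega=|B_1|,\qquad a=\nabla (H^p/p),\qquad d\sigma=H(\nu)\,d\mathcal H^{n-1}.$$
A *ball* is a translate of some $B_r$. For the Laplacian, $p=q=2$, $H=H^\circ=|\cdot|$ and $a(\xi)=\xi$.

The Robin problem with source $f$ is to find $u_f\in W^{1,p}(\Omega)$ such that
$$\int_\Omega a(\nabla u_f)\cdot\nabla\varphi+\beta\int_{\partial\Omega}|u_f|^{p-2}u_f\,\varphi\,d\sigma=\int_\Omega f\varphi\qquad\text{for all }\varphi\in W^{1,p}(\Omega).\tag{1}$$
The torsion function $u$ is the solution for $f\equiv1$. Define $R$ by $|\Omega|=\omega R^n$, and put
$$h(r)=\frac{r^q}{q\,n^{q-1}},\qquad \Phi(x)=h(H^\circ(x)),\qquad V=h(R)-\Phi,\qquad b=\Big(\frac R{n\beta}\Big)^{q-1}.$$
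The function $V$ is defined on all of $\mathbb R^n$. Its restriction to $B_R$ is the Dirichlet torsion function, and $v=b+V$ is the Robin torsion function of $B_R$.

For a measurable $g\ge0$, define
$$g^\star(r)=\inf\{t\ge0:|\{g>t\}|\le\omega r^n\},\qquad g^\sharp(x)=g^\star(H^\circ(x)).$$
On $\partial B_R$ we give $u^\sharp$ its limiting value from inside, namely $\inf_\Omega u$.

**Theorem 1 (comparison and rigidity).** *For all $n$, $p$, $H$, $\beta$ and $\Omega$ as above,*
$$u^\sharp(x)\le v(x)\qquad\text{for every }x\in\overline{B_R}.$$
*If equality holds at one point of $\overline{B_R}$, then $\Omega$ is a ball and $u$ is a translate of $v$.*

In particular, balls are the only maximizers of $\|u\|_m$ at fixed volume, for every $0<m\le\infty$. For the Laplacian the case $m=\infty$ reads
$$\sup_\Omega u\le \frac{R^2}{2n}+\frac R{n\beta}.$$
Theorem 1 answers Open Problem 1 of [3], the question of [9], and the three questions of [13]. The next theorem answers Open Problem 2 of [3].

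**Theorem 2 (general sources).** *Consider the Laplacian. Let $0\le f\in L^2(\Omega)$, $f\not\equiv0$, and let $v_f$ solve the Robin problem in $B_R$ with source $f^\sharp$. Then*
$$\|u_f\|_{L^1(\Omega)}\le\|v_f\|_{L^1(B_R)}.$$
*Equality holds if and only if $\Omega=x_0+B_R$ and $f(x_0+\cdot)=f^\sharp$ a.e., for some $x_0$.*

The Fraenkel asymmetry of a set $E$ is $\alpha(E)=\inf|E\triangle B|/|E|$, where $B$ ranges over balls with $|B|=|E|$.

**Theorem 3 (stability).** *For every $1\le m\le\infty$ there is $c=c(n,p,H,\beta,|\Omega|,m)>0$ such that*
$$\|v\|_{L^m(B_R)}-\|u\|_{L^m(\Omega)}\ge c\,\alpha(\Omega)^2 .$$
*For the Laplacian, the exponent $2$ is optimal for every $m$.*

### The method

The proofs in [3, 5] integrate a differential inequality for $\mu(t)=|\{u>t\}|$. That inequality contains the factor $\mu^{1-q/n}$, whose monotonicity is unfavourable when $p>n/(n-1)$.

We instead form a Minkowski combination $w$ of $u-b$ and $V$. For a particular weight, the Robin condition keeps the relevant contact points inside $\Omega$. A Jacobian estimate then shows that $|\{w>0\}|\le|\Omega|$, and that $w$ is a subsolution of the Dirichlet torsion problem on $\{w>0\}$. Talenti's Dirichlet argument bounds the rearrangement of $w_+$ from above, and the Brunn–Minkowski inequality bounds it from below in terms of $u^\sharp$.

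Minkowski combinations of solutions are familiar from Dirichlet problems; see Borell [6] and Salani [15]. The Jacobian estimate is of Alexandrov–Bakelman–Pucci type, as in Cabré's proof of the isoperimetric inequality [7]. The interpolation of contact maps follows an idea of McCann [14]. To our knowledge, the resulting reduction from Robin to Dirichlet conditions is new.

## 2. Preliminaries

The map $a$ is odd, continuous and strictly monotone, with inverse $\nabla((H^\circ)^q/q)$. It satisfies $a(\xi)\cdot\xi=H(\xi)^p$ and $H^\circ(a(\xi))=H(\xi)^{p-1}$. Away from $0$ it is smooth, and $Da$ is symmetric and positive definite. The function $\Phi$ is $C^1$, strictly convex, and smooth away from $0$. We have
$$a(\nabla\Phi(z))=\frac zn,\qquad \Phi(z)=\frac nq\,H(\nabla\Phi(z))^p .\tag{2}$$
Thus $-\operatorname{div}a(\nabla V)=1$ in $\mathbb R^n$. For $t\ge0$ we will repeatedly use
$$t<g^\star(r)\iff|\{g>t\}|>\omega r^n .$$

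**The Robin problem.** For bounded $f$, problem (1) has a unique solution. It is the minimizer of the coercive, strictly convex functional
$$\varphi\mapsto\frac1p\int_\Omega H(\nabla\varphi)^p+\frac\beta p\int_{\partial\Omega}|\varphi|^p\,d\sigma-\int_\Omega f\varphi .$$
A subsolution of (1) lies below a supersolution, as one sees by testing with the positive part of their difference. Hence $u\ge0$. Also, $u_f$ is bounded, by comparison with $\pm C_1(C_2-\Phi)$ for large $C_1,C_2$.

If $f$ is bounded and smooth in $\Omega$, then $u_f\in C^1(\Omega)$ with locally Hölder gradient [19]. By uniformly elliptic regularity, $u_f$ is then $C^2$ on $\{\nabla u_f\ne0\}$. We use no boundary regularity.

**Geometric inequalities.** Let $P(E)=\int_{\partial^*E}H(\nu)\,d\mathcal H^{n-1}$. Figalli, Maggi and Pratelli [11] proved that, for $0<|E|<\infty$,
$$P(E)\ge n\omega^{1/n}|E|^{1-1/n}\big(1+c_n\alpha(E)^2\big),\qquad c_n>0.\tag{3}$$
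Theorems 1 and 2 use only the classical Wulff inequality and its equality case, both contained in (3). We also use three standard facts:

* the coarea formula $\int H(Dg)=\int_0^\infty P(\{g>t\})\,dt$ for $0\le g\in BV(\mathbb R^n)$;
* the Brunn–Minkowski inequality;
* the Pólya–Szegő inequality $\int H(\nabla g^\sharp)^p\le\int H(\nabla g)^p$ for compactly supported Lipschitz $g\ge0$ [1].

## 3. From Robin to Dirichlet

Set
$$\kappa=\frac{b}{p\,h(R)},\qquad \lambda=\frac{\kappa}{1+\kappa}\in(0,1).$$
For the Laplacian, $\lambda=1/(1+\beta R)$. For $x\in\mathbb R^n$ define
$$w(x)=\sup\big\{(1-\lambda)(u(y)-b)+\lambda V(z):\ y\in\Omega,\ z\in\mathbb R^n,\ x=(1-\lambda)y+\lambda z\big\}.\tag{4}$$
Since $u$ and $\Omega$ are bounded, $w$ is locally Lipschitz and tends to $-\infty$ at infinity. Hence $G=\{w>0\}$ is bounded and open, possibly empty. At points where $w$ is differentiable, put
$$Y_\theta(x)=\frac{x+n\theta\,a(\nabla w(x))}{1-\theta}\quad(0\le\theta\le\lambda),\qquad Y=Y_\lambda .$$

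**Proposition 4.**

**(a)** *For every Borel $\varphi\ge0$ on $\mathbb R^n$, $\int_G\varphi(Y(x))\,dx\le\int_\Omega\varphi$. In particular $|G|\le|\Omega|$, and $Y(x)\in\Omega$ for a.e. $x\in G$.*

**(b)** *$-\operatorname{div}a(\nabla w)\le1$ in $G$, in the sense of distributions.*

**(c)** *For a.e. $x\in G$,*
$$u(Y(x))=\frac bq+(1+\kappa)\,w(x)+\frac{n\kappa}q\,H(\nabla w(x))^p .$$

*Proof.* **Step 1: a family of barriers.** Write
$$z(x,y)=\frac{x-(1-\lambda)y}{\lambda},\qquad \psi_x(y)=b-\kappa V(z(x,y))=\frac bq+\kappa\,\Phi(z(x,y)).$$
Then $w(x)=(1-\lambda)\sup_\Omega(u-\psi_x)$. With $z=z(x,y)$ we have $D_yz=-I/\kappa$, and therefore
$$\nabla_y\psi_x(y)=-\nabla\Phi(z),\qquad (1-\lambda)\nabla_x\psi_x(y)=\nabla\Phi(z).\tag{5}$$
By (2), $a(\nabla\psi_x)=-z/n$. So $\operatorname{div}a(\nabla\psi_x)=1/\kappa$, where the derivatives are in $y$.

The choice of $\kappa$ and Young's inequality give
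$$\psi_x=\frac bq+\frac bp\Big(\frac{H^\circ(z)}R\Big)^q\ \ge\ b\,\Big(\frac{H^\circ(z)}R\Big)^{q-1}.$$
Since $\beta b^{p-1}=R/n$, this says that $\beta\psi_x^{p-1}\ge H^\circ(z)/n$. Consequently, at every point and for *every* vector $\nu$,
$$a(\nabla\psi_x)\cdot\nu+\beta\psi_x^{p-1}H(\nu)\ \ge\ \frac{-z\cdot\nu+H^\circ(z)H(\nu)}n\ \ge\ 0 .$$
Integrating by parts, we obtain for all $0\le\varphi\in W^{1,p}(\Omega)$
$$\int_\Omega a(\nabla\psi_x)\cdot\nabla\varphi+\beta\int_{\partial\Omega}\psi_x^{p-1}\varphi\,d\sigma\ \ge\ -\frac1\kappa\int_\Omega\varphi .\tag{6}$$

**Step 2: approximation and interior contact.** Choose smooth functions $f_k$ on $\Omega$ with
$$-1/\kappa\le f_k\le f_{k+1}\le1,\qquad f_k\to1\ \text{pointwise},$$
and with $f_k=-1/\kappa$ outside a nonempty compact set $K_k\subset\Omega$. Let $u_k=u_{f_k}$.

By comparison, $u_k\le u_{k+1}\le u$. The sequence $(u_k)$ is bounded in $W^{1,p}(\Omega)$ and $f_k\to1$ in $L^q$, so it is a minimizing sequence for the functional that defines $u$. Thus $u_k\to u$ weakly in $W^{1,p}$, strongly in $L^p$, and a.e. by monotonicity.

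Define $w_k$, $G_k$ and $Y^k_\theta$ as above, with $u_k$ in place of $u$ and the same constants $b,R,\lambda$. We claim:
$$\text{for }x\in G_k,\text{ the supremum of }u_k-\psi_x\text{ over }\Omega\text{ is attained in }K_k.\tag{7}$$

Let $\ell=\max\{0,\max_{K_k}(u_k-\psi_x)\}$ and $\varphi=(u_k-\psi_x-\ell)_+$. Then $\varphi=0$ on $K_k$. Subtracting (6) from the equation for $u_k$ gives
$$\int_\Omega\big(a(\nabla u_k)-a(\nabla\psi_x)\big)\cdot\nabla\varphi+\beta\int_{\partial\Omega}\big(|u_k|^{p-2}u_k-\psi_x^{p-1}\big)\varphi\,d\sigma\le\int_\Omega\Big(f_k+\frac1\kappa\Big)\varphi=0 .$$
Both integrands on the left are nonnegative. By strict monotonicity, $\varphi$ has zero gradient and zero trace, so $\varphi=0$. Hence $\sup_\Omega(u_k-\psi_x)\le\ell$. For $x\in G_k$ this supremum is positive, so $\ell=\max_{K_k}(u_k-\psi_x)$. This proves (7).

**Step 3: the contact maps.** Fix $k$, and define continuous maps on $\Omega$ by
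$$Z(y)=-n\,a(\nabla u_k(y)),\qquad X_\gamma(y)=(1-\gamma)y+\gamma Z(y)\quad(0\le\gamma\le\lambda).$$
Let $G'_k\subset G_k$ be the set of points where $w_k$ is differentiable. It is a Borel set of full measure in $G_k$. Consider the Borel set
$$\Gamma=\big\{y\in K_k:\ x:=X_\lambda(y)\in G_k'\ \text{ and }\ w_k(x)=(1-\lambda)(u_k(y)-\psi_x(y))\big\}.$$
We establish four properties.

*(i) $X_\lambda(\Gamma)=G'_k$.* Given $x\in G_k'$, take a maximum point $y$ from (7). There $\nabla u_k(y)=\nabla\psi_x(y)$. Applying $a$ gives $Z(y)=z(x,y)$, that is, $x=X_\lambda(y)$.

*(ii) On $\Gamma$, $Y^k_\theta\circ X_\lambda=X_\gamma$, where $\gamma=(\lambda-\theta)/(1-\theta)$.* Let $y\in\Gamma$ and $x=X_\lambda(y)$. The function $x'\mapsto(1-\lambda)(u_k(y)-\psi_{x'}(y))$ touches $w_k$ from below at $x$. By (5),
$$\nabla w_k(x)=-\nabla\Phi(z(x,y)).\tag{8}$$
Thus $n\,a(\nabla w_k(x))=-Z(y)$, and (ii) follows by substitution.

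*(iii) $X_\gamma$ is injective on $\Gamma$ for $0\le\gamma<\lambda$.* This is clear for $\gamma=0$. Let $\gamma>0$, and suppose $X_\gamma(y_1)=X_\gamma(y_2)$ with $y_i\in\Gamma$. Put $z_i=Z(y_i)$ and $x_i=X_\lambda(y_i)$. Then
$$z(x_1,y_2)=(1-\eta)z_1+\eta z_2,\qquad z(x_2,y_1)=\eta z_1+(1-\eta)z_2,\qquad \eta=\frac{(1-\lambda)\gamma}{\lambda(1-\gamma)}\in(0,1).$$
Each $y_i$ maximizes $u_k-\psi_{x_i}$. Comparing $y_1$ with $y_2$ in both maximizations and adding, we get
$$\Phi(z_1)+\Phi(z_2)\le\Phi(z(x_1,y_2))+\Phi(z(x_2,y_1)).$$
Strict convexity of $\Phi$ forces $z_1=z_2$, and then $y_1=y_2$.

*(iv) The Jacobians $J_\gamma$ of $X_\gamma$ satisfy $0\le J_\lambda\le J_\gamma$ on $\Gamma$.* Split $\Gamma$ into $\Gamma_0=\Gamma\cap\{\nabla u_k=0\}$ and $\Gamma_1=\Gamma\setminus\Gamma_0$. On $\Gamma_0$, the map $X_\gamma$ agrees with the linear map $y\mapsto(1-\gamma)y$. There we set $J_\gamma=(1-\gamma)^n$, and the claim is clear.

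Let $y\in\Gamma_1$ and $x=X_\lambda(y)$. Then $z(x,y)=Z(y)\neq0$, so $u_k$ and $\psi_x$ are $C^2$ near $y$. At $y$ their gradients agree and $D^2(\psi_x-u_k)\ge0$. Hence, at $y$,
$$Da(\nabla u_k)\,D^2(\psi_x-u_k)=\frac1{n\kappa}I+\frac1nDZ=\frac1{n\lambda}DX_\lambda .$$
The left side is the product of a positive definite and a positive semidefinite symmetric matrix, so its eigenvalues are real and nonnegative. The eigenvalues $\zeta_i$ of $DZ(y)$ are therefore real, and
$$1-\lambda+\lambda\zeta_i\ge0,\qquad \sum_i\zeta_i=\operatorname{div}Z(y)=nf_k(y)\le n .$$
It follows that
$$j(\gamma):=J_\gamma(y)^{1/n}=\prod_i(1-\gamma+\gamma\zeta_i)^{1/n}$$
is a geometric mean of nonnegative affine functions on $[0,\lambda]$, and so is concave there. By the arithmetic–geometric mean inequality, $j\le1=j(0)$. A concave function with its maximum at the left endpoint is nonincreasing. This proves (iv).

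Now let $0<\theta\le\lambda$, so that $\gamma=(\lambda-\theta)/(1-\theta)\in[0,\lambda)$. Apply the area formula separately on $\Gamma_0$ and $\Gamma_1$. By (i)–(iv), for Borel $\varphi\ge0$,
$$\int_{G_k}\varphi(Y^k_\theta)\,dx\le\int_\Gamma\varphi(X_\gamma)J_\lambda\,dy\le\int_\Gamma\varphi(X_\gamma)J_\gamma\,dy=\int_{X_\gamma(\Gamma)}\varphi .$$
Since $X_0(\Gamma)=\Gamma\subset\Omega$, we conclude that
$$\int_{G_k}\varphi(Y^k_\theta)\le\int_{\mathbb R^n}\varphi\quad(0<\theta\le\lambda),\qquad \int_{G_k}\varphi(Y^k_\lambda)\le\int_\Omega\varphi .\tag{9}$$

**Step 4: passage to the limit.** We have $u_k\le u$, the convergence $u_k\uparrow u$ holds on a dense set, and $u$ is continuous. Hence $w_k\uparrow w$ everywhere and $G_k\uparrow G$.

Let $x\in G$ be a point where $w$ and all the $w_k$ are differentiable. For large $k$, let $y_k$ be a maximum point given by (7). For all $x'$,
$$w(x')\ge w_k(x')\ge w_k(x)+(1-\lambda)\big(\psi_x(y_k)-\psi_{x'}(y_k)\big).$$
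So any limit point $y\in\overline\Omega$ of $(y_k)$ satisfies
$$w(x')\ge w(x)+(1-\lambda)\big(\psi_x(y)-\psi_{x'}(y)\big)\qquad\text{for all }x'.$$
By (5), $\nabla w(x)=-\nabla\Phi(z(x,y))$, which means that $y=Y(x)$. Thus $y_k\to Y(x)$, and (8) gives $\nabla w_k(x)\to\nabla w(x)$.

By Fatou's lemma, (9) holds with $G,Y_\theta$ in place of $G_k,Y^k_\theta$, for all $0\le\varphi\in C_c(\mathbb R^n)$. These are inequalities between Radon measures, so they extend to Borel $\varphi\ge0$. This proves (a).

For (b), take $0\le\varphi\in C_c^\infty(G)$. We have shown that $\int_G(\varphi(Y_\theta(x))-\varphi(x))\,dx\le0$. Divide by $\theta$ and let $\theta\downarrow0$. As $\nabla w$ is bounded on $G$, dominated convergence gives
$$0\ge\int_G\nabla\varphi\cdot\big(x+n\,a(\nabla w)\big)=n\int_G\big(a(\nabla w)\cdot\nabla\varphi-\varphi\big).$$

For (c), we may assume by (a) that $Y(x)\in\Omega$. Letting $k\to\infty$ in $w_k(x)\le(1-\lambda)(u-\psi_x)(y_k)$ shows that $Y(x)$ maximizes $u-\psi_x$. Hence
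$$u(Y(x))=(1+\kappa)w(x)+\frac bq+\kappa\,\Phi\big(z(x,Y(x))\big).$$
Now use $\nabla w(x)=-\nabla\Phi(z(x,Y(x)))$ and (2). ∎

## 4. Dirichlet subsolutions

The next lemma is Talenti's argument [18] applied to subsolutions. Its equality case is in the spirit of Alvino, Lions and Trombetti [2]. We give the proof because we need equality at only one radius.

**Lemma 5.** *Let $g\ge0$ be Lipschitz on $\mathbb R^n$ with compact support, and let $M=\max g$. Suppose that $G=\{g>0\}$ satisfies $|G|\le\omega R^n$ and that $-\operatorname{div}a(\nabla g)\le1$ in $G$. Then*
$$M-h(r)\le g^\star(r)\le h(R)-h(r)\qquad(0\le r<R).\tag{10}$$
*If the second inequality is an equality for some $r\in[0,R)$, then $g$ is a translate of $V_+$.*

*Proof.* We may assume $M>0$. Every nonnegative Lipschitz function $\varphi$ vanishing outside $G$ is an admissible test function, because $(\varphi-\varepsilon)_+$ has compact support in $G$.

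Write $\mu(t)=|\{g>t\}|=\omega\rho(t)^n$. Testing with $\min\{(g-t)_+,\varepsilon\}$ gives $\int_{\{t<g\le t+\varepsilon\}}H(\nabla g)^p\le\varepsilon\mu(t)$. By the coarea formula and Hölder's inequality,
$$\int_t^{t+\varepsilon}P(\{g>s\})\,ds\le(\varepsilon\mu(t))^{1/p}\big(\mu(t)-\mu(t+\varepsilon)\big)^{1/q}.$$
So $P(\{g>t\})^q\le\mu^{q-1}(-\mu')$ for a.e. $t\in(0,M)$. Together with (3), this gives
$$-(h\circ\rho)'(t)\ \ge\ \Big(\frac{P(\{g>t\})}{n\omega\rho(t)^{n-1}}\Big)^q\ \ge\ 1 .\tag{11}$$
Since $h\circ\rho$ is nonincreasing, (11) implies that $t+h(\rho(t))$ is nonincreasing on $[0,M]$. Therefore
$$M\le t+h(\rho(t))\le h(R)\qquad(0\le t\le M).$$
As $t<g^\star(r)$ is equivalent to $\rho(t)>r$, we obtain (10).

Suppose now that $g^\star(r)=h(R)-h(r)=:t_0>0$. For $t<t_0$ we have $\rho(t)>r$, so $\lim_{t\uparrow t_0}(t+h(\rho(t)))\ge h(R)$. By monotonicity,
$$t+h(\rho(t))=h(R)\qquad(0\le t<t_0).\tag{12}$$
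Thus equality holds throughout (11) for a.e. $t<t_0$. For these $t$, the set $\{g>t\}$ is a ball up to a null set. Letting $t\downarrow0$, we see that $G$ is a ball of radius $R$ up to a null set. Translate so that this ball is $B_R$. Since $G$ is open, $G\subset B_R$.

For every admissible $\varphi$ we have
$$\int_G\big(a(\nabla g)-a(\nabla V)\big)\cdot\nabla\varphi\le0 .\tag{13}$$
Taking $\varphi=(g-V_+)_+$ gives $g\le V_+$. By (12), the sets $\{g>t\}$ and $\{V>t\}$ have equal measure for $0\le t<t_0$. The continuous functions $\min\{g,t_0\}\le\min\{V_+,t_0\}$ therefore have equal integrals, so they coincide. In particular $G=B_R$, and $g=V_+$ on $\{g<t_0\}$.

It follows that
$$\varphi=\frac{h(R)}{t_0}\min\{g,t_0\}+g-V_+$$
is nonnegative and admissible. Its first term contributes nothing to (13): on $\{0<g<t_0\}$ we have $\nabla g=\nabla V$, and on $\{g\ge t_0\}$ that term has zero gradient a.e. Hence
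$$\int_G\big(a(\nabla g)-a(\nabla V)\big)\cdot(\nabla g-\nabla V)\le0,$$
and strict monotonicity gives $g=V_+$. ∎

## 5. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** Let $g=w_+$. By Proposition 4(a) and (b), Lemma 5 applies to $g$.

Fix $r\in[0,R)$ and put $t_0=h(R)-h(r)$. We must show that $u^\star(r)\le b+t_0$. If $u^\star(r)=0$, this holds strictly. Otherwise let $0\le t<u^\star(r)$, so that $|\{u>t\}|>\omega r^n$. By the Brunn–Minkowski inequality, the open set
$$E=(1-\lambda)\{u>t\}+\lambda\{H^\circ\le r\}$$
has measure greater than $\omega r^n$. By (4), $w>(1-\lambda)(t-b)+\lambda t_0$ on $E$. Hence $g^\star(r)\ge(1-\lambda)(t-b)+\lambda t_0$; this is trivially true when the right side is negative. Letting $t\uparrow u^\star(r)$ and using (10), we obtain
$$(1-\lambda)\big(u^\star(r)-b\big)+\lambda t_0\ \le\ g^\star(r)\ \le\ t_0 .\tag{14}$$
Since $\lambda<1$, it follows that $u^\star(r)\le b+t_0$. Thus $u^\sharp\le v$ in $B_R$.

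Suppose $u^\star(r)=b+t_0$. Then (14) gives $g^\star(r)=t_0$, and Lemma 5 gives $g=V_+(\cdot-x_0)$ for some $x_0$. On $G=x_0+B_R$ we then have
$$Y(x)=\frac{x-\lambda(x-x_0)}{1-\lambda}=x+\kappa x_0 .$$
By Proposition 4(a), $\Omega$ contains almost every point of the ball $(1+\kappa)x_0+B_R$. The volumes are equal, so the two sets agree up to a null set. Each is the interior of its closure, so they coincide. By uniqueness, $u$ is a translate of $v$.

It remains to treat $\partial B_R$, where we argue as in [3]. Taking $\varphi=1$ in (1) gives
$$\beta\,(\inf u)^{p-1}P(\Omega)\le\beta\int_{\partial\Omega}u^{p-1}d\sigma=|\Omega|=\beta\, b^{p-1}P(B_R).\tag{15}$$
By (3), $\inf u\le b$, and equality forces $\Omega$ to be a ball. ∎

**Proof of Theorem 2.** Both $u_f$ and $v_f$ are nonnegative. Test the equation for $u_f$ with $u$, and the equation for $u$ with $u_f$. This gives $\int_\Omega u_f=\int_\Omega fu$. Likewise $\int_{B_R}v_f=\int_{B_R}f^\sharp v$. By the Hardy–Littlewood inequality and Theorem 1,
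$$\int_\Omega u_f=\int_\Omega fu\le\int_{B_R}f^\sharp u^\sharp\le\int_{B_R}f^\sharp v=\int_{B_R}v_f .$$

If equality holds, then $u^\sharp=v$ at some point, because $f\not\equiv0$. After a translation, $\Omega=B_R$ and $u=v$. Then $\int fv=\int f^\sharp v$. Since $v$ is strictly radially decreasing, the equality case of the Hardy–Littlewood inequality [12, Theorem 3.4] gives $f=f^\sharp$. The converse is clear. ∎

**Remark.** No $L^m$ norm with $m>1$ can replace $L^1$ in Theorem 2 in all dimensions. As in the examples of [3], let $\Omega$ be the union of $B_1$ and a distant ball, so that $R>1$, and let $f=\mathbf 1_{B_1}$. The explicit radial solutions satisfy $\beta u_f\to\mathbf 1_{B_1}/n$ and $\beta v_f\to R^{1-n}/n$ uniformly as $\beta\to0$. Hence
$$\|v_f\|_m/\|u_f\|_m\to R^{\,n/m-(n-1)},$$
which is less than $1$ when $m>n/(n-1)$. We do not treat the range $1<m\le n/(n-1)$ for general $f$ and $n\ge3$.

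## 6. Proof of Theorem 3

In this section, $c$ and $C$ denote positive constants depending only on $n,p,H,\beta,|\Omega|$ and $m$. Put
$$\mathcal D=\int_{B_R}v-\int_\Omega u\ \ge0 .$$
We show that $\mathcal D\le C(\|v\|_m-\|u\|_m)$ and that $\alpha(\Omega)^2\le C\mathcal D$.

**Step 1: the deficit controls $\mathcal D$ when $m<\infty$.** By Theorem 1,
$$v^m-(u^\sharp)^m\ge v^{m-1}(v-u^\sharp)\ge b^{m-1}(v-u^\sharp).$$
Therefore
$$b^{m-1}\mathcal D\le\|v\|_m^m-\|u\|_m^m\le m\|v\|_m^{m-1}\big(\|v\|_m-\|u\|_m\big).$$

**Step 2: the deficit controls $\mathcal D$ when $m=\infty$.** Let $\delta=v(0)-\sup u\ge0$ and $g=w_+$. Taking $z=0$ in (4) gives $\max g\ge h(R)-\delta$. The first inequality in (10) then gives $g^\sharp\ge V-\delta$ in $B_R$. Consequently
$$|G|\ge|\Omega|-C\delta,\qquad \int g\ge\int_{B_R}V-|\Omega|\,\delta .$$
The function $V$ minimizes $\frac1p\int H(\nabla\varphi)^p-\int\varphi$ over $W^{1,p}_0(B_R)$, and $g^\sharp$ is a competitor. With the Pólya–Szegő inequality, this gives
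$$\int H(\nabla g)^p\ge\int_{B_R}H(\nabla V)^p-p\,|\Omega|\,\delta .$$
Since $u\ge0$, Proposition 4(a) and (c) yield
$$\int_\Omega u\ \ge\ \int_Gu(Y(x))\,dx=\frac bq|G|+(1+\kappa)\int g+\frac{n\kappa}q\int H(\nabla g)^p .$$
On the other hand, (2) and the definition of $\kappa$ give the identity
$$v=\frac bq+(1+\kappa)V+\frac{n\kappa}qH(\nabla V)^p .$$
Integrating this over $B_R$ and comparing term by term gives $\mathcal D\le C\delta$.

**Step 3: $\alpha(\Omega)^2\le C\mathcal D$.** For the Laplacian this is known [10, 4]. We prove the general case by combining Theorem 1 with the level-set method of [3, 4, 5].

Let $U_t=\{u>t\}$, $\mu(t)=|U_t|$ and $\mu_0(t)=|\{x\in B_R:v>t\}|$. By Theorem 1,
$$\mu\le\mu_0,\qquad\int_0^\infty(\mu_0-\mu)\,dt=\mathcal D .$$
Choose $t_1\in(b,\,b+h(R)/2)$ with $\mu_0(t_1)-\mu(t_1)\le2\mathcal D/h(R)$. Since $\alpha\le2$, we may assume that $\mathcal D$ is small. Then $\mu\ge c$ on $[0,t_1]$.

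For $t>0$, let $\varphi=\varepsilon^{-1}\min\{(u-t)_+,\varepsilon\}$ and $S=\{t<u\le t+\varepsilon\}$. Equation (1) gives
$$\frac1\varepsilon\int_SH(\nabla u)^p+\beta\int_{\partial\Omega}u^{p-1}\varphi\,d\sigma\le\mu(t).$$
The coarea formula for the zero extension of $\varphi$ gives
$$\frac1\varepsilon\int_t^{t+\varepsilon}P(U_s)\,ds=\frac1\varepsilon\int_SH(\nabla u)+\int_{\partial\Omega}\varphi\,d\sigma .$$
Apply Hölder's inequality to the right side and let $\varepsilon\downarrow0$. For a.e. $t\in(0,t_1)$ we get
$$\mu(t)^{1-q}P(U_t)^q\le-\mu'(t)+\beta^{1-q}\int_{\partial\Omega\cap\{u>t\}}\frac{d\sigma}u .$$
Multiply by $t^{p-1}$ and integrate. Using the monotonicity of $\mu$, Fubini's theorem and (15), we find
$$\int_0^{t_1}t^{p-1}\mu^{1-q}P(U_t)^q\,dt\le(p-1)\int_0^{t_1}t^{p-2}\mu\,dt-t_1^{p-1}\mu(t_1)+\frac{|\Omega|}{p\beta^q}.\tag{16}$$

For $v$ on $B_R$, the differential inequality is an equality. So is (16), because $\mu_0$ is absolutely continuous and $t_1>b$. Subtract this equality from (16), and use (3), $\mu\ge c$ and $\mu\le\mu_0$. The result is
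$$c\int_0^{t_1}t^{p-1}\alpha(U_t)^2dt\le C\int_0^{t_1}\big|\mu_0^{1-q/n}-\mu^{1-q/n}\big|\,dt+t_1^{p-1}\big(\mu_0(t_1)-\mu(t_1)\big)\le C\mathcal D .$$
The last inequality holds because $s\mapsto s^{1-q/n}$ is Lipschitz on $[c,|\Omega|]$.

Hence $\alpha(U_t)^2\le C\mathcal D$ for some $t\in(b/4,b/2)$. Since $\mu_0=|\Omega|$ on $[0,b)$ and $\mu$ is nonincreasing, we also have $|\Omega\setminus U_t|\le2\mathcal D/b$. Comparing concentric balls gives
$$\alpha(\Omega)\le\alpha(U_t)+\frac{2|\Omega\setminus U_t|}{|\Omega|}\le C\sqrt{\mathcal D}.$$

**Step 4: optimality for the Laplacian.** Let $\Omega_\varepsilon=\operatorname{diag}(e^\varepsilon,e^{-\varepsilon},1,\dots,1)B_R$, with torsion function $u^\varepsilon$. These ellipsoids have the volume of $B_R$, and $\alpha(\Omega_\varepsilon)\ge c|\varepsilon|$ for small $\varepsilon$.

Pull $u^\varepsilon$ back to $B_R$. By Schauder theory and the implicit function theorem, the resulting positive function depends smoothly on $\varepsilon$ in $C^{2,1/2}(\overline{B_R})$. So $u^\varepsilon(0)$ and $\|u^\varepsilon\|_m$, for $m<\infty$, are smooth functions of $\varepsilon$. They are even in $\varepsilon$, as one sees by exchanging $x_1$ and $x_2$. Since $\|u^\varepsilon\|_\infty\ge u^\varepsilon(0)$, we conclude that
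$$0\le\|v\|_m-\|u^\varepsilon\|_m\le C\varepsilon^2\qquad(1\le m\le\infty).$$
Thus the exponent $2$ cannot be lowered. ∎
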